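\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Exact universality of random planar maps]{Exact universality of random planar maps with faces of bounded degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every infinite critical non-bipartite Boltzmann planar map with bounded face degrees is obtained, exactly in law, from the uniform infinite planar map by independent substitutions at the vertices and in the faces. The proof rests on an edge-deletion process that preserves the class of Boltzmann laws, and which also exhibits stable maps of all indices as nested submaps of a random quadrangulation.
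\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the reason why random planar maps with different face degrees look alike. Universality was first established for the radius and the profile, for quadrangulations in \cite{ChS} and then for Boltzmann laws in \cite{MM,Mi1,MW}. It was later established for the whole metric space, with the Brownian map as the limit \cite{LG,Mi2,BJM}; the non-bipartite laws of \cite{MW} were treated in \cite{ABA}. These theorems are asymptotic. Each family is encoded by its own labelled trees, and two families meet only in the limit.

Our goal is to show that they meet at a finite scale. We prove that in any critical non-bipartite Boltzmann map with bounded face degrees one can delete some edges and contract others, keeping a positive proportion, so that what remains is exactly a \emph{uniform} planar map. The original map is recovered from this minor by blowing up the vertices independently, and then subdividing the faces independently. The face weights affect only the law of the last subdivision. For instance, the uniform infinite triangulation and the uniform infinite pentangulation are two ways of filling the faces of one and the same random map.

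Some exact relations between different Boltzmann laws are known. Percolation clusters \cite{BCM} and gaskets of loop models \cite{LGM,BBG} are Boltzmann maps, but their weights are dictated by the model, whereas we need to reach prescribed weights. Core decompositions, used in \cite{Stu2} to transfer scaling limits, relate a family to its own subfamilies, and the growth schemes of \cite{CS} stay within one family. The couplings of \cite{GHS} compare several families with mated-CRT maps, up to polylogarithmic errors. Coarse-graining procedures meant to bring all discretizations to a common law were studied numerically in the physics literature, see \cite{JKK,Re}.

Our basic tool is a process in which every face deletes its edges at a rate depending on its degree. The law of the root component remains of Boltzmann type. The weights evolve as the potential of a one-matrix model does under a change of variables, a computation familiar from the transport method of \cite{GS,BFG}. Here, however, the Taylor coefficients of the vector field are jump intensities, so that they must all be nonnegative. The main difficulty is to steer the weights to a fixed target under this constraint (see Section \ref{sec:tail}).

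We do not treat unbounded degrees, and our only result on bipartite maps is Theorem \ref{th:stable}. We also do not prove that distances in the minor are asymptotically proportional to the original ones.

\section{Preliminaries}

\subsection{Boltzmann laws on planar maps}\label{sec:boltz}

All maps are planar and rooted at an oriented edge. Loops and multiple edges are allowed. The root face is the face on the left of the root edge, and $|\m|$ is the number of edges of $\m$. A weight sequence is a sequence $\q=(q_k,k\geq1)$ of nonnegative numbers with $q_k>0$ for some $k\geq3$. It is \emph{non-bipartite} if this $k$ can be taken odd. It defines a measure on maps with at least one edge by
$$w_\q(\m)=\prod_{\phi\text{ face of }\m}q_{\deg\phi}.$$
We call $\q$ admissible if the number of vertices is $w_\q$-integrable. Critical and regular critical sequences are as in \cite{Mi1,MW}; the definitions are recalled in Section \ref{sec:disk}.

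Let $\q$ be regular critical and let $\m_n$ have law $w_\q(\,\cdot\mid|\m|=n)$, where $n$ ranges over the possible values. By \cite{St}, $\m_n$ converges in law for the local topology to an infinite map $\m^\infty_\q$, which is one-ended and has finite vertex and face degrees. By \cite{Stu1} the convergence is quenched: for every bounded continuous $F$,
\begin{equation}\label{eq:quenched}
\overline F(\m_n)\longrightarrow\E[F(\m_\q^\infty)]\quad\text{in probability, where }\ \overline F(\m)=\frac1{2|\m|}\sum_eF(\m,e).
\end{equation}
The sum is over oriented edges, and $(\m,e)$ is $\m$ re-rooted at $e$.

For $v>0$ we denote by $\uu_v$ the regular critical sequence of the form $(vp^{-k},k\geq1)$; see Section \ref{sec:geom}. It gives weight $v$ to each face and $p^{-2}$ to each edge. In particular $w_{\uu_1}(\m)=12^{-|\m|}$, and $\m^\infty_{\uu_1}$ is the uniform infinite planar map (UIPM) of \cite{MN}.

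\subsection{Substitution rules}

A \emph{filling} of the $k$-gon is a finite map whose root face is bounded by a simple cycle of length $k$. The bare $k$-gon is allowed. A \emph{rule} is a sequence $\Pi=(\Pi_k,k\geq1)$, where $\Pi_k$ is a rotation-invariant probability measure on fillings of the $k$-gon.

To \emph{apply $\Pi$ to the faces} of $\m$, we draw in every face of degree $k$ an independent sample of $\Pi_k$, and keep the root edge. The result contains $\m$ as a submap. To \emph{apply $\Pi$ to the vertices} of $\m$, we apply it to the faces of the dual map and take the dual again. This replaces each vertex by an independent finite connected piece, and $\m$ is recovered by contracting the pieces. The images of a measure $w$ under the two operations are written $w\Pi$ and $w\Pi^*$.

We say that $\q'$ is a \emph{skeleton} of $\q$, and write $\q'\preccurlyeq\q$, if $w_{\q'}\Pi\leq w_\q$ for some rule $\Pi$.

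\begin{lemma}\label{lem:closed}
The relation $\preccurlyeq$ is transitive on admissible sequences. If $\q'\preccurlyeq\q^{(j)}$ for every $j$ and $w_{\q^{(j)}}\to w_\q$ in total variation, then $\q'\preccurlyeq\q$.
\end{lemma}

\begin{proof}
For transitivity, compose the rules. For the second assertion let $\Pi^{(j)}$ be the corresponding rules. If $w_{\q'}(\m)>0$ and $\m$ has a face of degree $k$, then
$$w_{\q'}(\m)\,\Pi_k^{(j)}(\text{at least $n$ inner edges})\leq w_{\q^{(j)}}(\{\n:|\n|\geq n\}).$$
So $(\Pi^{(j)}_k)_j$ is tight for every relevant $k$, and we can extract a limiting rule. A given map is produced in finitely many ways, so the inequality passes to the limit.
\end{proof}

For infinite maps we need to move the root to a typical edge of the new map. Apply $\Pi$ to the faces of a random map $\m$ and call the result $\n$. Let $k$ be the degree of the root face of $\m$, and let $\EE$ be the set of oriented edges of $\n$ whose left side lies in that face. Set
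\begin{equation}\label{eq:H}
H_F=\frac1k\sum_{e\in\EE}F(\n,e).
\end{equation}
The number $\E[H_1]$ is the mean number of edges of $\n$ per edge of $\m$, and we call it the \emph{expansion factor}. When it is finite, $F\mapsto\E[H_F]/\E[H_1]$ is the law of $\n$ \emph{after re-rooting}. The same notions for vertices are defined by duality.

\subsection{Statement of the main results}

\begin{theorem}\label{th:main}
Let $\q$ be a critical non-bipartite weight sequence with finite support. For every sufficiently small $v>0$ there exist a rule $\Pi$, and a rule $\Gamma$ depending only on $v$, such that the following holds.
\begin{enumerate}
\item[(i)] We have $w_{\uu_1}\Gamma^*\leq v^{-2}w_{\uu_v}$ and $w_{\uu_v}\Pi\leq w_\q$.
\item[(ii)] When $\Gamma$ is applied to the vertices of the UIPM, the expansion factor is finite and the result has, after re-rooting, the law of $\m^\infty_{\uu_v}$.
\item[(iii)] When $\Pi$ is applied to the faces of $\m^\infty_{\uu_v}$, the expansion factor is finite and the result has, after re-rooting, the law of $\m_\q^\infty$.
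\end{enumerate}
\end{theorem}

Thus, up to the position of the root, $\m^\infty_\q$ contains the UIPM as a minor which retains a positive density of the edges. The same $v$ can be used for finitely many sequences $\q$, and the corresponding infinite maps then share the submap $\m^\infty_{\uu_v}$.

Assertion (i) is the finite counterpart. On an event of positive probability, a $\q$-Boltzmann map comes with a minor whose law is proportional to $12^{-|\m|}$, and which is therefore uniform given its size. This is not an effect of small maps, since the sizes of the map and of the minor both have tails of order $n^{-3/2}$.

The method also connects different universality classes.

\begin{theorem}\label{th:stable}
There are critical bipartite weight sequences $\q^\alpha$, $1<\alpha\leq2$, with the following properties. The sequence $\q^2$ is that of critical quadrangulations. For $\alpha<2$ we have $q^\alpha_{2k}\sim C_\alpha c_\alpha^{-2k}k^{-\alpha-1/2}$, where $C_\alpha>0$ and $c_\alpha$ is the growth rate of the disk functions. Finally $\q^{\alpha'}\preccurlyeq\q^\alpha$ whenever $\alpha'<\alpha$.
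\end{theorem}

For $\alpha<2$ these are maps with large faces in the sense of \cite{LGM}, whose scaling limits are the stable carpets and gaskets of \cite{CMR}.

\subsection{Disk functions}\label{sec:disk}

Set $U(x)=\sum_kq_kx^k/k$. Given $r>0$ and $S\geq0$, let $X=S+2r\cos\theta$ and write $\av{\cdot}$ for the average over $\theta\in[0,2\pi]$. We use the notation
$$c=c_+=S+2r,\quad c_-=S-2r,\quad\mu_j=\av{X^j},\quad\Delta(x)=\sqrt{(x-c_+)(x-c_-)},$$
so that $0\leq\mu_j\leq c^j$ and $\av{1/(x-X)}=1/\Delta(x)$.

Miermont's criterion \cite[Proposition 1]{Mi1}, written with $z^+=r^2$ and $z^\diamondsuit=S$, says that $\q$ is admissible if and only if the system
\begin{equation}\label{eq:system}
S=\av{U'(X)},\qquad r^2=1+r\av{U'(X)\cos\theta}
\end{equation}
has a solution with $\av{U''(X)(1+\cos\theta)}\leq1$. This last quantity is the Perron eigenvalue of the Jacobian of the right-hand sides in the variables $(S,r^2)$. The solution is then unique, and $r^2\geq1$ and $S^2$ are partition functions of pointed maps. We have $S>0$ in the non-bipartite case, and $S=0$ when all odd weights vanish \cite{MM}. The sequence is \emph{critical} if the eigenvalue equals $1$, and \emph{regular critical} if in addition the radius of convergence of $U$ exceeds $c$.

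For a power series $A$ we define
$$\D A(x)=\av{\frac{A(x)-A(X)}{x-X}},\qquad\text{so that}\qquad\D(x^k)=\sum_{j<k}\mu_{k-1-j}\,x^j.$$
We have
\begin{equation}\label{eq:D}
\frac{A(x)}{\Delta(x)}=\D A(x)+\av{\frac{A(X)}{x-X}},\qquad\D A(c_\pm)=\av{A'(X)(1\pm\cos\theta)}.
\end{equation}
The first identity splits a Laurent series into nonnegative and negative powers. The second is an integration by parts in $\theta$. Set $M=1-\D U'$. Criticality means that $M(c)=0$. Since $\D U'$ has nonnegative coefficients, $M$ is positive on $(-c,c)$ and strictly decreasing on the positive axis.

Let $w^\circ(\bb)$ be the product of the weights of the non-root faces of $\bb$. The \emph{disk function} $W_\ell$ is the sum of $w^\circ(\bb)$ over maps with root face of degree $\ell$, with $W_0=1$ for the map reduced to a vertex. Let $E_\ell$ be the sum of $|\bb|w^\circ(\bb)$ over the same set, and let $W(x)=\sum_\ell W_\ell x^{-\ell-1}$. For admissible $\q$,
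\begin{gather}
y(x):=x-U'(x)-2W(x)=M(x)\Delta(x)\qquad\text{on }|x|=c,\label{eq:disk}\\
E_\ell=Sr\av{X^\ell\cos\theta}+r^2\av{X^\ell\cos2\theta}\leq c^{\ell+2}.\label{eq:cyl}
\end{gather}
See \cite[Section 3]{Bu} for \eqref{eq:disk}. Formula \eqref{eq:cyl} is the classical cylinder formula with a second boundary of length $2$; see \cite[Chapter 3]{Ey} or \cite[Section 9]{BG}. Doubling the root edge shows that
\begin{equation}\label{eq:mass}
\sum_\m w_\q(\m)=W_2-1,\qquad\sum_\m(|\m|+1)w_\q(\m)=E_2-1=r^4+2r^2S^2-1.
\end{equation}
If $\q$ is regular critical and non-bipartite, then $W_\ell>0$ for every $\ell$. By \eqref{eq:disk}, the $W_\ell$ are the moments of the density $M|\Delta|/2\pi$ on $[c_-,c_+]$, so that $W_\ell^{1/\ell}\to c$.

Last, consider a smooth family of solutions of \eqref{eq:system}, and set $B=-\partial_tU$. Differentiate the two equations, divide the second by $r$, and use $\av{U'(X)\cos\theta}=2r\av{U''(X)\sin^2\theta}$. The sum and the difference of the results read
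\begin{equation}\label{eq:var}
M(c_\pm)\,\dot c_\pm=-\D B(c_\pm).
\end{equation}

\subsection{Uniform maps with a weight per face}\label{sec:geom}

Let $q_k=vp^{-k}$, so that $U(x)=-v\log(1-x/p)$. For $p>c$ we have
\begin{equation}\label{eq:eta}
\D\Big(\frac v{p-x}\Big)=\frac\eta{p-x},\qquad\text{where }\eta=\frac v{\Delta(p)}.
\end{equation}
Write $p=S+r(\xi+1/\xi)$ with $0<\xi<1$. Then \eqref{eq:system} becomes $S=\eta$ and $r^2=1+r\eta\xi$, while criticality becomes $\eta=p-c$. Solving these equations gives the classical parametrization (compare \cite{Ar})
$$r^2=\frac1{\xi(2-\xi)},\qquad v=\frac{(1-\xi)^3(1+\xi)}{\xi^3(2-\xi)},\qquad p^2=\frac{4(1-\xi+\xi^2)^2}{\xi^3(2-\xi)}.$$
The function $\xi\mapsto v$ is a decreasing diffeomorphism onto $(0,\infty)$. So $\uu_v$ exists, is unique and depends smoothly on $v$. For this sequence $M(x)=(c-x)/(p-x)$.

Changing $\xi$ into $1-\xi$ changes $(v,p^2)$ into $(1/v,p^2/v)$. By Euler's formula,
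\begin{equation}\label{eq:dual}
\text{duality maps }w_{\uu_{1/v}}\text{ to }v^{-2}w_{\uu_v}.
\end{equation}
Hence the dual of $\m^\infty_{\uu_{1/v}}$ has the law of $\m^\infty_{\uu_v}$.

\section{A comparison theorem for Boltzmann laws}

Let $f(x)=\sum_{k\geq1}f_kx^{k-1}$ be a power series. Given an admissible sequence $\q$, we set for $n\geq1$
$$I_n=\sum_{k+j=n+2}f_kq_j+2\sum_{\ell\geq0}f_{n+\ell+2}W_\ell.$$
When $\q$ and $f$ depend on a time parameter, we consider the equation
\begin{equation}\label{eq:flow}
\dot q_n=n(I_n-f_n)\quad(n\geq1),\qquad\text{that is,}\qquad\partial_tU=-[fy]_{\geq1},
\end{equation}
where $[\,\cdot\,]_{\geq1}$ keeps the positive powers of a Laurent series on $|x|=c$. If the $f_k$ are nonnegative, the identity $y(c)=0$ gives
\begin{equation}\label{eq:Ibound}
\sum_nI_nc^n\leq f(c)\big(U'(c)+2W(c)\big)=cf(c).
\end{equation}

\begin{theorem}\label{th:flow}
Let $(\q(t),f(t))$, $0\leq t\leq T$, solve \eqref{eq:flow}, with $\q(t)$ admissible. Assume that:
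\begin{enumerate}
\item[(a)] each $q_k$ is $C^1$, each $f_k$ is continuous and nonnegative, and $c$ and $f(c)$ are bounded;
\item[(b)] either all the $q_k$ are positive on $[0,T]$, or this holds for even $k$ and $q_k=f_k=0$ for odd $k$.
\end{enumerate}
Then $\q(T)\preccurlyeq\q(0)$.
\end{theorem}

We prove this first. We then construct a solution of \eqref{eq:flow} from a finitely supported sequence to $\uu_v$, by creating a geometric tail and removing the initial weights afterwards.

\subsection{Deleting edges and reversing time}

\begin{proof}[Proof of Theorem \ref{th:flow}]
Write $w_t=w_{\q(t)}$, and consider only maps of positive weight. For an oriented edge $e$, let $\deg e$ be the degree of the face on its left. We define two jump processes.

In the \emph{deletion process}, time runs forward and every oriented edge $e$ rings at rate $f_{\deg e}/q_{\deg e}$. The underlying edge is then deleted, and we keep the component of the root edge. If the root edge itself is deleted, the process is killed.

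In the \emph{growth process}, time runs backward from $T$. At every corner of every face of degree $n$, the following moves occur.
\begin{enumerate}
\item[$\bullet$] For $k,j\geq1$ with $k+j=n+2$, at rate $f_kq_j/q_n$, we draw from this corner an oriented chord with a face of degree $k$ on its left and a face of degree $j$ on its right.
\item[$\bullet$] For every map $\bb$ with root face of degree $\ell\geq0$, and for each of two orientations, at rate $f_{n+\ell+2}w^\circ(\bb)/q_n$, we join this corner to the root corner of $\bb$ by an oriented bridge.
\end{enumerate}
The total rate at such a corner is $I_n/q_n$.

The growth moves from $\m$ are in bijection with the pairs $(\n,e)$ such that deleting $e$ from $\n$ leaves $\m$. The two kinds of move correspond to whether or not $e$ is a bridge. In both cases
\begin{equation}\label{eq:balance}
w_t(\m)\times(\text{rate of the growth move})=w_t(\n)\times(\text{rate of }e).
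\end{equation}
Let $G_t(\m)$ and $D_t(\m)$ be the total rates of the two processes at $\m$, killing included. By \eqref{eq:flow},
\begin{equation}\label{eq:logder}
\partial_t\log w_t(\m)=G_t(\m)-D_t(\m).
\end{equation}

Fix $s\in[0,T]$. Consider a trajectory which equals $\m_i$ on $(t_i,t_{i+1})$, where $s=t_0<\dots<t_{h+1}=T$, and in which the moves are specified. Let $g_i$ and $d_i$ be the growth and deletion rates of the move at time $t_i$. Applying \eqref{eq:balance} at each jump and \eqref{eq:logder} between jumps, we get
$$w_T(\m_h)\prod_{i=1}^hg_i\prod_{i=0}^he^{-\int_{t_i}^{t_{i+1}}G_t(\m_i)\dd t}=w_s(\m_0)\prod_{i=1}^hd_i\prod_{i=0}^he^{-\int_{t_i}^{t_{i+1}}D_t(\m_i)\dd t}.$$
Start the growth process from the measure $w_T$, and let $\pi_s$ be its distribution at time $s$ on the event that it has made finitely many jumps. We sum and integrate the last identity over all trajectories with a given $\m_0$. The right side gives $w_s(\m_0)$ times the probability that the deletion process survives. Hence $\pi_s\leq w_s$.

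The integral of the total number of growth moves is therefore at most
$$\int_0^T\sum_\m w_t(\m)\sum_e\frac{I_{\deg e}}{q_{\deg e}}\dd t=\int_0^T2\sum_nI_nE_n\dd t\leq\int_0^T2c^3f(c)\dd t<\infty.$$
Here we exchanged the roles of $e$ and the root, and then used \eqref{eq:cyl} and \eqref{eq:Ibound}. So the growth process does not explode.

The rates in a face depend only on its degree and are the same at all its corners. The faces of the initial map thus evolve independently, and their final contents define a rule $\Pi$. We conclude that $w_T\Pi=\pi_0\leq w_0$.
\end{proof}

Here is a first application.

\begin{proposition}\label{prop:geom}
If $0<v'<v$ then $\uu_{v'}\preccurlyeq\uu_v$.
\end{proposition}

\begin{proof}
Let $\q(t)=\uu_{v-t}$, and set $B=-\partial_tU$ and $f=\D B/M$. By \eqref{eq:D} we have $[fy]_{\geq1}=[\Delta\,\D B]_{\geq1}=B$, which is \eqref{eq:flow}, provided $f$ converges at $c$.

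Up to a constant, $B$ is the sum of a multiple of $1/(p-x)$ and of
$$-\log(1-x/p)=\int_p^\infty\Big(\frac1{u-x}-\frac1u\Big)\dd u.$$
By \eqref{eq:eta} it follows that
$$(p-x)\,\D B(x)=\int_p^\infty\frac{p-x}{u-x}\,\frac{\mathrm{d}u}{\Delta(u)}+\text{const}.$$
The constant is determined by $\D B(c)=0$, which follows from \eqref{eq:var} and criticality. Since $M=(c-x)/(p-x)$, we find
$$f(x)=\int_p^\infty\frac{u-p}{(u-c)\Delta(u)}\,\frac{\mathrm{d}u}{u-x}.$$
This series has positive coefficients and radius of convergence $p>c$, so Theorem \ref{th:flow} applies.
\end{proof}

\subsection{Flows with one pole}

Fix an integer $L\geq3$ and $v>0$. Let $\CC$ be the set of critical sequences with $q_k>0$ for every $k$ and
$$U(x)=P(x)-v\log(1-x/p),\qquad P(x)=\sum_{k=1}^L\frac{s_k}kx^k,$$
for some $p>c$ and some real numbers $s_k$. By \eqref{eq:eta} and $M(c)=0$, there is a polynomial $Q$ of degree at most $L-2$ such that
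\begin{equation}\label{eq:Q}
(c-x)Q=(p-x)(1-\D P')-\eta,\qquad y=Q\,\frac{(c-x)\Delta}{p-x}.
\end{equation}
We call $(Q,c_-,c,p)$ the \emph{state}. The next lemma reduces \eqref{eq:flow} to an ordinary differential equation on states.

\begin{lemma}\label{lem:ode}
Let $f$ be holomorphic near $\{|x|\leq p\}$, real on the real axis, and depend smoothly on the state in a neighborhood of the state of some $\q\in\CC$. Assume that $N=fQ$ is a polynomial of degree at most $L-1$. Then \eqref{eq:flow} has a local solution started from $\q$, along which
$$\dot c_\pm=-f(c_\pm),\qquad\dot p=-f(p),$$
and $-\dot P$ is, up to a constant, the polynomial part of $fy$ at infinity. The solution stays in $\CC$ as long as $q_1,\dots,q_L$ stay positive.
\end{lemma}

\begin{proof}
We add to the three equations of the statement the equation
$$\dot Q=N'+\frac32\,\frac{N+\dot cQ}{x-c}+\frac12\,\frac{N+\dot c_-Q}{x-c_-}-\frac{N+\dot pQ}{x-p}.$$
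Each numerator vanishes at the corresponding pole, so the right side is a polynomial of degree at most $L-2$. This is a smooth finite-dimensional system. Define $y$ from its solution by the second formula in \eqref{eq:Q}. Taking logarithmic derivatives shows that
$$\partial_ty=(fy)'.$$

Define $x-U'$ as the sum of the polynomial part of $y$ at infinity and of its polar part at $p$. The function $fy$ is single-valued outside $[c_-,c]$. So the residue of $y$ at $p$ and its integral around $[c_-,c]$ do not depend on time. It follows that $U$ keeps the required form, and that $x-U'-y=2/x+O(x^{-2})$ is holomorphic outside $[c_-,c]$.

Divide this relation by $\Delta$ and apply \eqref{eq:D} to $A=x-U'$. The nonnegative powers give $y/\Delta=1-\D U'$, so that $M(c)=0$. The coefficients of $x^{-1}$ and $x^{-2}$ give $\av{X-U'(X)}=0$ and $\av{X(X-U'(X))}=2$, which is \eqref{eq:system}. While the weights are positive, \eqref{eq:system} and continuity give $S\geq q_1>0$ and $r\geq1$. So the sequence is critical, and $y$ is its function \eqref{eq:disk}. Equation \eqref{eq:flow} and the formula for $\dot P$ follow by taking the relevant parts of $\partial_ty=(fy)'$.
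\end{proof}

\subsection{Estimates for the creation of a geometric tail}\label{sec:tail}

From now on $\q^0$ is a sequence as in Theorem \ref{th:main}, and the superscript $0$ marks the quantities attached to it. Let $d\geq3$ be its largest degree, and take $L=2d-2$. We bring a pole from infinity to a point close to $c$, while changing the first $L$ weights very little.

\begin{proposition}\label{prop:tail}
Let $\delta_0\in(0,1)$. For every sufficiently small $v$ there are sequences $\q^{(j)}$ and $\widetilde\q^{(j)}$ in $\CC$, defined for large $j$, such that $w_{\q^{(j)}}\to w_{\q^0}$ in total variation, $\widetilde\q^{(j)}\preccurlyeq\q^{(j)}$, and $\widetilde\q^{(j)}$ satisfies
\begin{equation}\label{eq:target}
p-c<\delta_0,\qquad c<c^0+1,\qquad s_k\geq q_k^0/2\quad(1\leq k\leq L).
\end{equation}
\end{proposition}

\begin{proof}
We use two large constants $K,\Omega$ and two small constants $\varepsilon\leq\delta_0/4$ and $v$, chosen in this order. The constants $C$ and $\kappa$, and those implicit in $\asymp$ and $O$, depend only on $\q^0$ and $\delta_0$. Further dependence is shown by a subscript. Set $p_*=c^0+\delta_0/2$. We call $\q\in\CC$ \emph{good} if $p\geq p_*$ and
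$$|c_\pm-c^0_\pm|<\varepsilon,\qquad|q_k-q_k^0|<\varepsilon\quad(k\leq d),\qquad q_k<\varepsilon p^{-L}\quad(d<k\leq L).$$

\smallskip
\emph{Step 1: the zeros of $Q$.} Let $\q$ be good and set $M_P=1-\D P'$. Since $s_k=q_k-vp^{-k}$, we have $|s_k-q_k^0|\leq(\varepsilon+v)\min(1,p^{d-k})$. Therefore
\begin{equation}\label{eq:close}
|M_P(x)-M^0(x)|\leq C_\Omega(\varepsilon+v)p^{d-2}\qquad\text{for }|x|\leq\Omega p.
\end{equation}
Moreover $\eta\asymp v/p$. The polynomial $M^0$ has degree $d-2$ and leading coefficient $-q_d^0$. By Rouch\'e's theorem, applied to \eqref{eq:Q} and $(p-x)M^0$, the polynomial $Q$ has exactly $d-2$ zeros in $\{|x|<\Omega p\}$ and none on the boundary circle. It has at most $d-2$ other zeros $\zeta$, and we set $Q_2(x)=\prod_\zeta(1-x/\zeta)$.

The polynomial $M^0$ is negative on $(c^0,\infty)$. So \eqref{eq:close} and Cauchy's estimate give $-M_P\asymp p^{d-2}$ and $M_P'=O(p^{d-3})$ on $[p,2p]$. On this interval $Q=0$ is equivalent to $(x-p)|M_P(x)|=\eta$. There is a solution, every solution has $x-p\asymp vp^{1-d}$, and the left side has positive derivative at every solution. Hence $Q$ has exactly one zero $b$ in $[p,2p]$. It is simple, and
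\begin{equation}\label{eq:b}
b-p\asymp vp^{1-d}.
\end{equation}
Both $b$ and $Q_2$ depend smoothly on the state.

\smallskip
\emph{Step 2: the vector field.} Define positive numbers by
$$\gamma_n=W^0_{d-2-n}\quad(1\leq n\leq d-2),\qquad\gamma_{d-1}=\gamma_1q_d^0/2,\qquad\gamma_d=1,$$
and set
$$h(x)=\sum_{k\geq1}h_kx^{k-1}=K\sum_{k=1}^d\gamma_kx^{k-1}+\frac{x^d}{1-x/b},\qquad f=\frac h{Q_2}.$$
The last term of $h$ moves the pole, and the first keeps the weights positive. The quotient $Q/Q_2$ is a polynomial of degree $d-2$ vanishing at $b$. So $fQ$ is a polynomial of degree at most $2d-3=L-1$, and Lemma \ref{lem:ode} applies.

Write $1/Q_2=1+\sum_{i\geq1}e_ix^i$. Since $b\leq2p$, we have $\sum_i|e_i|b^i\leq(1-2/\Omega)^{2-d}-1$. Also $h_{k-i}\leq C_Kb^ih_k$ for $0\leq i<k$. By taking $\Omega$ large we thus get
\begin{equation}\label{eq:fh}
0.9\,h_k\leq f_k\leq1.1\,h_k\qquad\text{for every }k\geq1.
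\end{equation}

A good sequence satisfies $\q\geq(1-C\varepsilon)\q^0$. So for small $\varepsilon$ we have $q_d\geq0.9\,q_d^0$, and $W_\ell\geq0.9\,W^0_\ell$ for $\ell\leq d$. Keeping one term in $I_n$, we obtain
\begin{align*}
I_n&\geq2f_dW_{d-2-n}\geq1.6\,K\gamma_n&&(n\leq d-2),\\
I_{d-1}&\geq f_1q_d\geq1.6\,K\gamma_{d-1},\\
I_n&\geq f_{n-d+2}\,q_d\geq0.8\,K\gamma_{n-d+2}\,q_d^0&&(d<n\leq L).
\end{align*}
On the other hand $f_n\leq1.1\,K\gamma_n$ for $n<d$, and $f_n\leq1.1$ for $n>d$. Hence there is $\kappa>0$ such that, for large $K$,
\begin{equation}\label{eq:increase}
\dot q_n\geq\kappa K\qquad(n\leq L,\ n\neq d).
\end{equation}

\smallskip
\emph{Step 3: the initial conditions.} We look for a critical sequence of the form
$$q_k^{(j)}=\lambda_jq_k^0+vj^{-\max(k,L+1)},$$
for which $p=j$. For the weights $\lambda\q^0$, consider \eqref{eq:system} and $M(c)=0$ as three equations in $(c_-,c,\lambda)$. Their linearization at $(c_-^0,c^0,1)$ is injective. Indeed, for a vector in the kernel, \eqref{eq:var} at $c_+$ gives $\dot\lambda\,\D U^0(c^0)=0$, so $\dot\lambda=0$. Then \eqref{eq:var} at $c_-$ gives $\dot c_-=0$, because $|c_-^0|<c^0$ implies $M^0(c_-^0)>0$. The third equation then reads $\dot c\,\av{(U^0)'''(X)(1+\cos\theta)^2}=0$, so $\dot c=0$.

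The perturbation of $U$ tends to $0$ on compact sets as $j\to\infty$. The implicit function theorem therefore yields $\q^{(j)}\in\CC$ with $\lambda_j\to1$ and $c_\pm\to c^0_\pm$. The measures $w_{\q^{(j)}}$ converge pointwise, and their masses converge by \eqref{eq:disk} and \eqref{eq:mass}. So they converge in total variation. For large $j$, the sequence $\q^{(j)}$ is good even with $\varepsilon/2$ in place of $\varepsilon$.

\smallskip
\emph{Step 4: the flow.} We run the flow of Lemma \ref{lem:ode} from $\q^{(j)}$ as long as the sequence is good. By \eqref{eq:b} and \eqref{eq:fh}, if $v\leq1/K$ then $-\dot p=f(p)\asymp p^{2d}/v$. Consequently
$$t\leq Cv\,p(t)^{-L-1}.$$
Since $b-c\geq\delta_0/4$, we have $|\dot c_\pm|\leq f(c)\leq C_K$. By \eqref{eq:Ibound}, $|\dot q_n|\leq C_K$ for $n\leq L$. Thus $c_\pm,q_1,\dots,q_L$ have moved by at most $C_Kv\,p(t)^{-L-1}$ at time $t$. For small $v$, uniformly in $j$, the strict inequalities defining a good sequence persist with $3\varepsilon/4$ in place of $\varepsilon$. The weights stay positive by \eqref{eq:increase}.

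For fixed $j$ the state remains in a compact set on which the vector field is smooth. So the solution exists until the time $T$ at which $p=p_*$, and the estimate for $\dot p$ gives $T\geq v/C$. Set $\widetilde\q^{(j)}=\q(T)$. Theorem \ref{th:flow} gives $\widetilde\q^{(j)}\preccurlyeq\q^{(j)}$.

The first two conditions in \eqref{eq:target}, and the third for $k=d$, hold because $\q(T)$ is good and $v$ is small. For $k\neq d$, \eqref{eq:increase} gives
$$s_k\geq\lambda_jq_k^0+\kappa Kv/C-v\geq q_k^0/2,$$
provided that $K\geq C/\kappa$.
\end{proof}

\subsection{Removing the polynomial part}

Fix an odd $k_0$ with $q^0_{k_0}>0$, and set
$$\sigma=\min\Big(1,\frac{q^0_{k_0}}{4k_0}\Big),\qquad\delta_0=\frac\sigma{2L(c^0+1)^L}.$$

\begin{proposition}\label{prop:remove}
If $\q\in\CC$ satisfies \eqref{eq:target} with this $\delta_0$, then $\uu_v\preccurlyeq\q$.
\end{proposition}

\begin{proof}
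Write $\delta=p-c$. For a polynomial $A$, define the polynomial
$$\T A(x)=A(x)-\delta\,\frac{A(c)-A(x)}{c-x}=\frac{(p-x)A(x)-\delta A(c)}{c-x}.$$
By \eqref{eq:Q} we have $Q=1-\T\D P'$ and $Q(p)=\eta/\delta$.

Let $B$ be a fixed polynomial of degree at most $L$ with $B(0)=0$, and take $f=\T\D B/Q$ in Lemma \ref{lem:ode}. Then
$$fy=\Delta\,\D B-\delta\,\D B(c)\,\frac{\Delta}{p-x}.$$
By \eqref{eq:D} this is $B+O(1)$ at infinity, so that $\dot P=-B$.

Let $P_0$ be the initial polynomial part. We first choose $B=P_0-\sigma x$, which gives $P_t=(1-t)P_0+t\sigma x$ for $0\leq t\leq1$. This polynomial has nonnegative coefficients, so all weights stay positive.

We check that $f$ has nonnegative coefficients as long as $\delta<\delta_0$ and $c<c^0+1$. For even $n$ we have $\mu_n\geq1$. So \eqref{eq:system} gives $S\geq(1-t)q^0_{k_0}/2+t\sigma\geq\sigma$. For odd $n$ we have $\mu_n\geq S$, and hence $\mu_n\geq\sigma$ for every $n$. For $0\leq n<k\leq L$, the coefficient of $x^{k-1-n}$ in $\T\D(x^k)$ is
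$$\mu_n-\delta\sum_{i<n}c^{n-1-i}\mu_i\geq\mu_n-\delta nc^{n-1}\geq\mu_n/2.$$
Therefore $\T\D P_t'$ and $\T\D P_0$ have nonnegative coefficients. The constant term of the latter is at least $q^0_{k_0}/(4k_0)\geq\sigma$. Since $\T\D(\sigma x)=\sigma$, the polynomial $\T\D B$ has nonnegative coefficients too. Finally $\T\D P'_t(p)=1-\eta/\delta<1$. It follows that
$$f=\T\D B\sum_{i\geq0}(\T\D P_t')^i$$
is holomorphic near $\{|x|\leq p\}$ and has nonnegative coefficients.

In particular $\dot c=-f(c)\leq0$ and $\dot\delta=f(c)-f(p)\leq0$, so the two conditions on $\delta$ and $c$ persist. The quantity $Q(p)=v/(\delta\Delta(p))$ is bounded below, so $f'$ is bounded on $[0,p]$. Hence $\delta$ decreases at most exponentially. The state stays in a compact set on which the vector field is smooth, and the solution exists on $[0,1]$.

At time $1$ we have $P=\sigma x$. We then choose $B=\sigma x$, for which $Q=1$ and $f=\sigma$. One more unit of time brings $P$ to $0$. The final sequence is regular critical and of the form $(vp^{-k})$, so it is $\uu_v$. We conclude by Theorem \ref{th:flow} and transitivity.
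\end{proof}

\subsection{From domination to equality in infinite volume}

\begin{proposition}\label{prop:infinite}
Let $\q'$ and $\q$ be regular critical and non-bipartite, and assume that $w_{\q'}\Pi\leq w_\q$. When $\Pi$ is applied to the faces of $\m^\infty_{\q'}$, the expansion factor is finite and the result has, after re-rooting, the law of $\m^\infty_\q$.
\end{proposition}

We need some standard size estimates, which we derive for completeness.

\begin{lemma}\label{lem:size}
Let $\q$ be regular critical and non-bipartite. For $g\in[1/2,1)$ set $Z_g=\sum_\m|\m|^2g^{|\m|}w_\q(\m)$, and let $Z_{g,k}$ be the contribution of the maps whose root face has degree $k$. Then
$$\sum_{|\m|\geq n}|\m|\,w_\q(\m)\leq Cn^{-1/2},\qquad Z_g\asymp(1-g)^{-1/2},\qquad Z_{g,k}\leq Ckq_kc^kZ_g.$$
\end{lemma}

\begin{proof}
The weights $g^{k/2}q_k$ define the measure $g^{|\m|}w_\q(\m)$. Their parameters $r(g),S(g),c(g)$ are smooth for $g<1$ and increase to $r,S,c$. The quantity $\av{U_g''(X)(1+\cos\theta)}$ is a power series in $(\sqrt g,r,S)$ with nonnegative coefficients. It converges near $(1,r,S)$ and has positive partial derivatives there. So $M_g(c(g))\asymp c-c(g)+1-g$.

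By \eqref{eq:var} we have $M_g(c(g))\,c'(g)\asymp1$. It follows that $c-c(g)\asymp(1-g)^{1/2}$ and $c'(g)\asymp(1-g)^{-1/2}$. By \eqref{eq:mass},
$$\sum_\m|\m|(1-g^{|\m|})w_\q(\m)\leq C(1-g)^{1/2}\qquad\text{and}\qquad Z_g\asymp c'(g).$$
These give the first two assertions, taking $g=1-1/n$ for the first.

For the third, note that $Z_{g,k}=g\,\partial_g\big(q_kg^{k/2}E_k(g)\big)$. By \eqref{eq:cyl}, $E_k$ is a homogeneous polynomial of degree $k+2$ in $(r,S)$ with nonnegative coefficients. Hence $\partial_gE_k\leq Ck\,c'(g)E_k$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:infinite}]
Primes mark the quantities attached to $\q'$. Let $\m_g$ have law $|\m|^2g^{|\m|}w_{\q'}(\m)/Z'_g$, and let $\n_g$ be obtained by applying $\Pi$ to its faces. Set $n_g=1/(1-g)$. As $g\uparrow1$, the size of $\m_g$ tends to infinity in probability, so $\m_g$ converges locally to $\m^\infty_{\q'}$.

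Since $|\m_g|\leq|\n_g|$, the hypothesis and Lemma \ref{lem:size} give
$$\P(\n_g=\n)\leq Cn_g^{-1/2}\min(|\n|,n_g)^2\,w_\q(\n).$$
The right side is a mixture of the laws $w_\q(\,\cdot\mid|\n|=n)$. Its total mass is bounded, by the first estimate of Lemma \ref{lem:size}, and the mass of each fixed $n$ tends to $0$. So \eqref{eq:quenched} implies that, for every bounded continuous $F$,
\begin{equation}\label{eq:emp}
\overline F(\n_g)\longrightarrow\E[F(\m^\infty_\q)]\qquad\text{in probability.}
\end{equation}

Define $H_F$ from $(\m_g,\n_g)$ by \eqref{eq:H}. We claim that $H_1$ is bounded in $L^{6/5}$. Let $\zeta_k$ have the law of $\#\EE$ in a face of degree $k$. The maps with root face of degree $k$ have $w_{\q'}$-mass $q'_kW'_k$. So the hypothesis and Lemma \ref{lem:size} give
$$q'_kW'_k\,\E\big[\zeta_k^{7/5}\big]\leq\sum_\n(2|\n|)^{7/5}w_\q(\n)<\infty.$$
By Jensen's inequality and the last estimate of Lemma \ref{lem:size},
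$$\E\big[H_1^{6/5}\big]\leq C\sum_kk\,\big(q'_kc'^k\big)^{1/7}\big(c'^k/W'_k\big)^{6/7}.$$
This series converges, because $q'_kc'^k$ decays exponentially and $(W'_k)^{1/k}\to c'$. The claim follows.

The law of $(\m_g,\n_g)$ is invariant under re-rooting at a uniform oriented edge of $\m_g$. Averaging over the root, we get
$$\E[H_F]=\E\big[Y_g\,\overline F(\n_g)\big],\qquad\text{where }Y_g=|\n_g|/|\m_g|.$$
The variable $Y_g$ is the average of $H_1$ over all roots, so it is also bounded in $L^{6/5}$. By \eqref{eq:emp},
$$\E[H_F]-\E[H_1]\,\E[F(\m^\infty_\q)]\longrightarrow0.$$
A ball of the filled map is determined by finitely many faces and their fillings. Local convergence and uniform integrability thus show that $\E[H_F]$ and $\E[H_1]$ converge to the corresponding quantities for $\m^\infty_{\q'}$, and that these are finite. This completes the proof.
\end{proof}

\subsection{Proofs of Theorem \ref{th:main} and of Theorem \ref{th:stable}}

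\begin{proof}[Proof of Theorem \ref{th:main}]
Take $\q^0=\q$, let $\delta_0$ be as in Proposition \ref{prop:remove}, and let $v<1$ be small enough for Proposition \ref{prop:tail}. These two propositions give $\uu_v\preccurlyeq\widetilde\q^{(j)}\preccurlyeq\q^{(j)}$ for all large $j$. By Lemma \ref{lem:closed} we obtain $\uu_v\preccurlyeq\q$, which provides the rule $\Pi$.

Proposition \ref{prop:geom} provides a rule $\Gamma$ with $w_{\uu_1}\Gamma\leq w_{\uu_{1/v}}$. Taking duals and using \eqref{eq:dual}, we get $w_{\uu_1}\Gamma^*\leq v^{-2}w_{\uu_v}$. This proves (i). Assertion (ii) is the dual of Proposition \ref{prop:infinite} for the pair $(\uu_1,\uu_{1/v})$. Assertion (iii) is the same proposition for the pair $(\uu_v,\q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stable}]
For $1<\alpha\leq2$ set $\beta=\alpha-1/2$ and
$$\rho(x)=\frac{\sqrt8}{3\pi}\Big(1-\frac{x^2}{c^2}\Big)^\beta,\qquad|x|\leq c,$$
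where $c=c_\alpha$ makes $\rho$ a probability density. In particular $c_2=\sqrt8$. We define $\q^\alpha$ by
\begin{equation}\label{eq:pot}
x^2/2-U(x)=2\int\log|x-u|\,\rho(u)\dd u+\text{const},\qquad|x|<c.
\end{equation}
Write $z=x/c$. The relation $(1-z^2)\partial_z\rho=-2\beta z\rho$ shows that $a(z)=c\,(x-U'(x))$ solves $(1-z^2)a'+2\beta za=4\alpha$. So $a(z)=\sum_{j\geq0}a_jz^{2j+1}$, with $a_0=4\alpha$ and $(2j+1)a_j=(2j-2\alpha)a_{j-1}$. Thus
$$q_2^\alpha=1-4\alpha/c^2,\qquad q^\alpha_{2j+2}=-a_jc^{-2j-2}\quad(j\geq1).$$
For $\alpha=2$ the only nonzero weight is $q_4=1/12$. For $\alpha<2$ the weights $q^\alpha_{2j+2}$, $j\geq1$, are positive and have the stated asymptotics.

Take $t=2-\alpha$ as time, and define $f$ by $f(0)=0$ and $(f\rho)'=\partial_t\rho$. Differentiating \eqref{eq:pot} in $t$ and integrating by parts, we get
$$-\partial_tU(x)=f(x)\big(x-U'(x)\big)-2\int\frac{f(x)-f(u)}{x-u}\,\rho(u)\dd u+\text{const}.$$
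This is \eqref{eq:flow}, with the moments of $\rho$ in the place of the $W_\ell$.

Let us check the signs. Write $f(x)=c\,\varphi(z)$. Then
$$(1-z^2)\varphi'-2\beta z\varphi=-(1-z^2)\log(1-z^2)+2\beta(\dot c/c)z^2.$$
Hence $\varphi(z)=\sum_{j\geq1}\varphi_jz^{2j+1}$ in the unit disk, with
$$(2j+1)\varphi_j=(2j-1+2\beta)\varphi_{j-1}-\frac1{j(j-1)}\qquad(j\geq2).$$
If $\varphi_i\leq0$ for some $i\geq1$, this recursion gives $\varphi_j\leq-C^{-1}j^{\beta-1}$ for all $j>i$, so that $f(x)\to-\infty$ as $x\uparrow c$. But $f(x)=-\rho(x)^{-1}\int_x^c\partial_t\rho$ and $\partial_t\rho=O((c-x)^{\beta-1})$. So $f$ is bounded on $[0,c)$, locally uniformly in $t$. Therefore all the $\varphi_j$ are positive, and $f(c)$ is locally bounded.

Since $f_2=0$, equation \eqref{eq:flow} gives $\dot q_2>0$, so that $0<q_2^\alpha<1$ for $\alpha<2$. Collapsing the faces of degree $2$ replaces $q_k$ by $q_k(1-q_2)^{-k/2}$ for $k\geq4$, and multiplies $W_\ell$ by $(1-q_2)^{\ell/2}$. The resulting weights $-a_j(4\alpha)^{-j-1}$ are those of \cite{ABM} and \cite[Section 6]{BC}. It is shown in \cite{BC} that they are admissible and critical, and the disk functions given there are the moments of the density proportional to $(4\alpha-x^2)^\beta$. So $\q^\alpha$ is critical, and its disk functions are the moments of $\rho$.

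Theorem \ref{th:flow} now gives $\q^{\alpha'}\preccurlyeq\q^\alpha$ for $\alpha'<\alpha<2$. As $\alpha\uparrow2$, the measure $w_{\q^\alpha}$ converges to $w_{\q^2}$ pointwise, and in total mass by \eqref{eq:mass}. The case $\alpha=2$ follows from Lemma \ref{lem:closed}.
\end{proof}

\end{document}
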